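\documentclass[11pt]{article}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\I}{\mathcal I}
\newcommand{\LL}{\mathcal L}
\newcommand{\T}{\mathcal T}
\newcommand{\J}{\mathbf J}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\esssup}{ess\,sup}

\title{H\"older regularity and shocks for porous medium equations\\ with nonlocal pressure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

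\begin{abstract}
We prove H\"older continuity of bounded, possibly sign-changing, weak solutions to
\[
\partial_t u=\dv\big(|u|^{m-1}\nabla(-\Delta)^{-s}(|u|^{q-1}u)\big)
\]
for all $m>1$, $q>0$ and $s\in(0,\frac12)$. For $q=1$ this carries the theorem of Caffarelli, Soria and V\'azquez from $m=2$ to every $m>1$. When $q=1$ and $m\ne2$, the restriction on $s$ is sharp: the estimate fails at $s=\frac12$, and smooth data produce discontinuous solutions for $s>\frac12$.
\end{abstract}

\tableofcontents

\section{Introduction}

This article studies the regularity of weak solutions to the porous medium equation with nonlocal pressure
\begin{equation}\label{main}
\partial_t u=\dv\big(|u|^{m-1}\nabla(-\Delta)^{-s}(|u|^{q-1}u)\big),\qquad x\in\R^N,
\end{equation}
where $m>1$, $q>0$ and $s\in(0,1)$. The model case is $q=1$, $u\ge0$. Our proof of H\"older continuity rests on two tools.
\begin{itemize}
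\item \emph{The good term in the nonlocal energy estimate}, which couples the points above a level to the points below it. Adimurthi, Prasad and Tewary \cite{APT} used it for the parabolic fractional $p$-Laplacian to get a shrinking lemma with a polynomial rate, and from this an expansion of positivity with a tail alternative. We follow their scheme. Their other tool, an exponential change of the time variable, is not needed here.
\item \emph{A chain rule that treats the drift and the diffusion in \eqref{main} together.} Both are written through the same kind of Taylor remainder. A pointwise inequality then absorbs the drift into the dissipation, good term included, even across the degenerate level $u=0$. The chain rule holds for every bounded solution of finite energy, however it was constructed.
\end{itemize}

Two phenomena appear that are absent when $m=2$. First, regularity depends on the order of the equation. Solutions are H\"older continuous for $s<\frac12$, but they can develop shocks for $s>\frac12$ (Remark \ref{rem:why}). Second, for $m>2$ the loss of regularity is unavoidable: \emph{every} nonnegative, compactly supported solution of finite dissipation suffers it (Theorem \ref{thmB}).

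H\"older continuity was proved for nonnegative solutions with $m=2$, $q=1$ by Caffarelli, Soria and V\'azquez \cite{CSV}, and for the exponent $s=\frac12$ in \cite{CV2}. Imbert, Tarhini and Vigneron \cite{ITV} extended this to $m=2$, $q\ge1$. In these works the mobility $|u|^{m-1}$ is linear. For $q=1$ and all $m>1$, solutions were constructed by Stan, del Teso and V\'azquez \cite{STV1,STV2}, and their regularity was left open. We know of no earlier H\"older estimate for $m\ne2$, for $q<1$, or for sign-changing solutions.

\subsection{A brief history of the problem}

The equation with $m=2$, $q=1$ was introduced in several dimensions by Caffarelli and V\'azquez \cite{CV1}. In one dimension it describes dislocation densities \cite{BKM}. Nonlinear pressures were considered in \cite{BIK} and the full family \eqref{main} in \cite{DD}. For $q=1$, supports spread with finite speed when $m\ge2$ \cite{STV1,STV2}. In the limiting case $s=1$ the equation has no diffusive part, and shocks were studied in \cite{CGV}. Shocks also occur in the Burgers equation with fractional dissipation of order less than one \cite{ADV}.

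A different nonlocal porous medium equation is $\partial_tu+(-\Delta)^\sigma\varphi(u)=0$. Its regularity theory is well developed; see \cite{PQR} and the recent papers \cite{CDS,Li}. That equation has no drift and obeys a comparison principle, and its theory does not cover \eqref{main}.

\subsection{On the good term and intrinsic scaling}

The good term was exploited for linear equations by Caffarelli, Chan and Vasseur \cite{CCV}, and for fractional $p$-minimizers by Cozzi \cite{Cozzi}. The idea that it can absorb a nonlocal drift is due to \cite{CSV}. Intrinsic scaling goes back to DiBenedetto \cite{DiB}; for its nonlocal form see \cite{APT,Liao2}. Our treatment of levels near to and away from zero is in the spirit of \cite{Liao1}. The chain rule combines the convexity identity of \cite{CC} with a commutator argument of the kind used for Onsager's conjecture \cite{CCFS}. Characteristics of continuous solutions to balance laws were studied by Dafermos \cite{Daf}.

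\begin{remark}
We assume throughout that solutions are bounded. The solutions constructed in \cite{STV2} from integrable data are bounded away from the initial time.
\end{remark}

\section{Notations and Auxiliary Results}

\subsection{Notations}
\begin{description}
\item[N1:] We put $\alpha=2-2s$ and $Q_\rho=B_\rho\times(-\rho^\alpha,0)$. Thus $s<\frac12$ means $\alpha>1$.
\item[N2:] The \emph{data} are $N,s,m,q$. The symbols $\lesssim$ and $\approx$, and the letters $c,C$, involve constants depending only on the data, unless we say otherwise.
\item[N3:] We fix a radial $j\in C_c^\infty(B_1)$ with $j\ge0$ and $\int j=1$, and put $j_\ve=\ve^{-N}j(\cdot/\ve)$. Convolutions act in $x$ only.
\item[N4:] For a locally absolutely continuous $g$ on $\R$, we write $\widetilde g$ for a primitive and put
\[
\B_g(a,b)=\int_a^b\big(g(\sigma)-g(a)\big)\,d\sigma=\int_{[a,b]}g'(\sigma)\,|b-\sigma|\,d\sigma .
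\]
Here $[a,b]$ is the interval with endpoints $a$ and $b$, in either order.
\item[N5:] In integrals involving $x$ and $y$ we write $r=|x-y|$. The functions $\B_g$, and $\D$ defined below, are then evaluated at $(w(x,t),w(y,t))$.
\item[N6:] $A(k,\rho,t)=\{x\in B_\rho:w(x,t)>k\}$.
\end{description}

\subsection{Structure of the equation}

Let $\Gamma(z)=z|z|^{-N-\alpha}$ and $V[f]=\mathrm{P.V.}\,\Gamma*f$. Then $-\nabla(-\Delta)^{-s}$ is a positive multiple of $V$, and we absorb the multiple into the time variable. Set
\[
w=|u|^{q-1}u,\quad \kappa=\frac1q,\quad \mu=\frac{m-1}q,\quad \beta(a)=|a|^{\kappa-1}a,\quad M(a)=|a|^\mu .
\]
Equation \eqref{main} becomes
\begin{equation}\label{eqw}
\partial_t\beta(w)+\dv\big(M(w)V[w]\big)=0 .
\end{equation}
It is invariant under translations, under $w\mapsto-w$, and under
\begin{equation}\label{scaling}
w\mapsto \ell^{-1}w(\rho x,\ell^{-\chi}\rho^\alpha t),\qquad \chi=\mu+1-\kappa,\quad \ell,\rho>0 .
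\end{equation}

When $\alpha>1$ we also use the odd kernels and the operators
\[
\Gamma_\rho(z)=\frac{z}{|z|^{N}\max\{|z|,\rho\}^{\alpha}},\qquad
\LL_{\ve,\rho}f(x)=\alpha\,\mathrm{P.V.}\!\int_{\ve<r<\rho}\frac{f(x)-f(y)}{r^{N+\alpha}}\,dy .
\]
Note that $|\Gamma_\rho|\le|\Gamma|$, that $\Gamma_\rho=\Gamma$ outside $B_\rho$, and that $\|\Gamma_\rho\|_{L^1}=C\rho^{1-\alpha}$. Since
$\dv\Gamma_\rho=|\partial B_1|\rho^{-\alpha}\delta_0-\alpha|z|^{-N-\alpha}1_{\{|z|>\rho\}}$, we have
\begin{equation}\label{divW}
\dv(\Gamma_\rho*f)=\LL_{\rho,\infty}f\qquad\text{for bounded }f .
\end{equation}
We write $W_\rho=\Gamma_\rho*w$.

\subsection{Function spaces}

The seminorm of $H^{1-s}(\Omega)$ is given by
$[f]_{\Omega}^2=\iint_{\Omega\times\Omega}|f(x)-f(y)|^2r^{-N-\alpha}\,dx\,dy$. Put
\[
\D(a,b)=(|a|+|b|)^\mu|a-b|^2,\qquad \mathsf e(x,t)=\int_{\R^N}\frac{\D}{r^{N+\alpha}}\,dy .
\]
By Lemma \ref{elem} below, $\D(a,b)\approx\big||a|^{\mu/2}a-|b|^{\mu/2}b\big|^2$. So for bounded $w$, the condition $|w|^{\mu/2}w\in L^2_{\rm loc}(I;H^{1-s}_{\rm loc}(\R^N))$ is equivalent to $\mathsf e\in L^1_{\rm loc}(\R^N\times I)$.

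\subsection{Definition of weak solution}

\begin{definition}\label{def}
A function $u=\beta(w)\in L^\infty(\R^N\times I)$ is a \emph{weak solution} if $\mathsf e\in L^1_{\rm loc}(\R^N\times I)$ and $\partial_tu+\dv\J=0$ in distributions, where
\[
\J=\lim_{\ve\to0}M(w)\,\big(V[w]*j_\ve\big)
\]
in the sense of distributions. If $s\ge\frac12$ we also require $w\in L^\infty(I;L^1(\R^N))$. We refer to both $u$ and $w$ as the solution.
\end{definition}

Whenever $V[w]$ is locally integrable, $\J$ is the ordinary product $M(w)V[w]$. This is always the case for $s\ge\frac12$. For $s<\frac12$ the limit exists by Lemma \ref{flux}.

\subsection{Auxiliary Results}

\begin{lemma}\label{elem}
For $p>-1$ and real $a\ne b$, with constants depending only on $p$,
\[
\int_{[a,b]}|\sigma|^p\,d\sigma\approx(|a|+|b|)^p|a-b|,\qquad
\int_{[a,b]}|\sigma|^p|b-\sigma|\,d\sigma\approx(|a|+|b|)^p|a-b|^2 .
\]
\end{lemma}
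\begin{proof}
For $i=0,1$, the function $(a,b)\mapsto\int_0^1|a+\theta(b-a)|^p(1-\theta)^i\,d\theta$ is homogeneous of degree $p$. It is positive and continuous on $\{|a|+|b|=1\}$.
\end{proof}

The definition of $\B_g$ says that $g(a)(b-a)=\widetilde g(b)-\widetilde g(a)-\B_g(a,b)$. Hence, for bounded $w$, odd $K\in L^1$ and $0<\ve<\rho$,
\begin{align}
g(w)\,(K*w)&=K*\widetilde g(w)-\int K(x-y)\,\B_g\,dy,\label{odd}\\
g(w)\,\LL_{\ve,\rho}w&=\LL_{\ve,\rho}\,\widetilde g(w)+\alpha\int_{\ve<r<\rho}\frac{\B_g}{r^{N+\alpha}}\,dy.\label{even}
\end{align}

\begin{lemma}\label{flux}
Let $\alpha>1$, let $w$ be bounded and let $\mathsf e\in L^1_{\rm loc}$. Then $\J$ exists, and for every $\rho>0$
\[
\J=M(w)W_\rho+(\Gamma-\Gamma_\rho)*\widetilde M(w)-R_\rho,\qquad R_\rho=\int(\Gamma-\Gamma_\rho)(x-y)\,\B_M\,dy .
\]
On compact sets, $\|R_\rho\|_{L^2}=o(\rho^{1-\alpha/2})$ as $\rho\to0$.
\end{lemma}
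\begin{proof}
Constants here depend also on $\|w\|_\infty$. By Lemma \ref{elem},
$|\B_M(a,b)|\le C(|a|+|b|)^{\mu-1}|a-b|^2\le C\D(a,b)^{1/2}$ on the range of $w$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{CS}
\int_{r<\rho}\D^{1/2}\,r^{1-N-\alpha}\,dy\le C\rho^{1-\alpha/2}\Big(\int_{r<\rho}\D\, r^{-N-\alpha}\,dy\Big)^{1/2}.
\end{equation}
This proves the bound for $R_\rho$. The kernels $\Gamma*j_\ve$ are odd and integrable, they are bounded by $C|z|^{1-N-\alpha}$, and they converge to $\Gamma$ away from the origin. By \eqref{odd} and dominated convergence,
$\J=V[\widetilde M(w)]-\int\Gamma(x-y)\B_M\,dy$. Now subtract \eqref{odd} with $K=\Gamma_\rho$ and $g=M$.
\end{proof}

We will use the following parabolic embedding \cite[Lemma 2.3]{DZZ}.

\begin{theorem}\label{sob}
For $1\le\rho\le2$ and an interval $I$,
\[
\int_I\!\int_{B_\rho}|f|^{2(1+\frac\alpha N)}\,dx\,dt\lesssim\Big(\int_I\big([f]_{B_\rho}^2+\|f\|_{L^2(B_\rho)}^2\big)dt\Big)\Big(\esssup_{I}\|f\|^2_{L^2(B_\rho)}\Big)^{\frac\alpha N}.
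\]
\end{theorem}

The next result of \cite{STV2} supplies solutions to which our theorems apply.

\begin{theorem}\label{STV}
Let $q=1$, $m>1$, $0<s<1$ and $0\le u_0\in L^1\cap L^\infty(\R^N)$. There is a nonnegative weak solution on $\R^N\times(0,\infty)$ with initial datum $u_0$ such that
\begin{gather}
\|u(t)\|_1=\|u_0\|_1,\qquad \|u(t)\|_\infty\le\|u_0\|_\infty,\label{bounds}\\
\int_0^\infty\big[u^{(m+1)/2}\big]_{\R^N}^2\,dt<\infty.\label{diss}
\end{gather}
If $m\ge2$ and $u_0$ has compact support, the support of $u$ is bounded on bounded time intervals.
\end{theorem}

\subsection{Main results}

\begin{theorem}\label{thmA}
Let $m>1$, $q>0$ and $0<s<\frac12$. There are $C>0$ and $\gamma\in(0,1)$, depending only on the data, with the following property. Every weak solution $u$ of \eqref{main} in $\R^N\times(0,T)$ with $L=\|u\|_\infty>0$ has a representative such that
\[
|u(x,t)-u(x',t')|\le CL\left(\frac{|x-x'|}{(L^{m+q-2}\,t_0)^{1/(2-2s)}}+\frac{|t-t'|}{t_0}\right)^{\gamma}
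\]
for all $x,x'\in\R^N$ and $0<t_0\le t,t'<T$.
\end{theorem}

\begin{theorem}\label{thmB}
Let $q=1$ and $m>2$. Let $u\ge0$ be a nonzero weak solution in $\R^N\times(0,\infty)$ that satisfies \eqref{diss} and whose support is bounded on bounded time intervals. Let $t_0>0$.
\begin{enumerate}
\item[(a)] If $s>\frac12$, then $u$ has no continuous representative in $\R^N\times(t_0,\infty)$.
\item[(b)] If $s\le\frac12$, then $u$ is not locally H\"older continuous in $\R^N\times(t_0,\infty)$ with any exponent $\gamma>1-2s$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thmC}
Let $q=1$, $m>1$ and $m\ne2$.
\begin{enumerate}
\item[(a)] Let $s>\frac12$. There is a radial $0\le u_0\in C_c^\infty(\R^N)$ such that no nonnegative weak solution with datum $u_0$ that satisfies \eqref{bounds}, and is radial if $N\ge2$, is continuous in $\R^N\times(0,1)$.
\item[(b)] Let $s=\frac12$ and $N=1$. There are no $C>0$ and $\gamma\in(0,1)$ such that all solutions of Theorem \ref{STV} with $\|u_0\|_\infty=3$ satisfy $[u(\cdot,t)]_{C^\gamma(\R)}\le Ct^{-\gamma}$ for a.e.\ $t\in(0,1)$.
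\end{enumerate}
\end{theorem}

The estimate ruled out in (b) is the spatial part of Theorem \ref{thmA} at $s=\frac12$.

\section{Preliminary Results}\label{sec3}

In Sections \ref{sec3}--\ref{sec6} we assume $1<\alpha<2$.

\subsection{Chain rule}

Given a Lipschitz function $\phi$ on $\R$, choose $F,G,H,\Psi$ with
\begin{equation}\label{FGH}
F'=\phi\beta',\qquad G'=\phi'M,\qquad H=\phi M-G,\qquad \Psi'=\phi M .
\end{equation}
Then $H'=\phi M'$, and $\Psi=\widetilde G+\widetilde H$ up to a constant.

\begin{proposition}\label{chain}
Let $w$ be a weak solution in $\R^N\times I$. For all $\rho>0$ and $\zeta\in C_c^\infty(\R^N\times I)$,
\begin{multline}\label{identity}
\iint\Big(F(w)\partial_t\zeta+H(w)W_\rho\cdot\nabla\zeta-G(w)\zeta\dv W_\rho-\Psi(w)\LL_{0,\rho}\zeta\Big)dx\,dt\\
=\iiint_{r<\rho}\Big(\alpha\,\zeta(x,t)\frac{\B_G}{r^{N+\alpha}}+\B_H\,(\Gamma-\Gamma_\rho)(x-y)\cdot\nabla\zeta(x,t)\Big)dy\,dx\,dt .
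\end{multline}
\end{proposition}

\begin{proof}
Constants in this proof depend also on $\|w\|_\infty$, $\phi$ and $\zeta$.

\medskip\noindent\textbf{Step 1:} \emph{Reduction to $\phi$ vanishing near zero.}
The identity does not depend on the constants of integration in \eqref{FGH}. For $\phi\equiv1$ it is the equation itself, by Lemma \ref{flux}. By Lemma \ref{elem},
\begin{equation}\label{dom}
|\B_G|\le C\D,\qquad |\B_H|\le C\D^{1/2},
\end{equation}
where $C$ depends on $\phi$ only through the bounds for $\phi$ and $\phi'$ on $[-\|w\|_\infty,\|w\|_\infty]$. By \eqref{CS} and dominated convergence, it therefore suffices to consider smooth $\phi$ that are constant near zero. By linearity we may assume that $\phi=0$ on some interval $[-\theta,\theta]$. We normalize $F,G,H,\Psi$ to vanish there.

\medskip\noindent\textbf{Step 2:} \emph{Control of increments.}
Let $u_\ve=u*j_\ve$ and $w_\ve=\beta^{-1}(u_\ve)$, and put
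\[
S=\{(x,t)\in\operatorname{spt}\zeta:\max\{|w|,|w_\ve|\}\ge\theta\}.
\]
Let $P(z)=|z|^{1-N}(1+|z|)^{-3}$ and $P_\ve=\ve^{-N}P(\cdot/\ve)$, and define $D_\ve\ge0$ by
\[
D_\ve(x,t)^2=\int\D\,P_\ve(x-y)\,dy .
\]
We have $\ve^{-\alpha}r^{N+\alpha}P_\ve=(r/\ve)^{1+\alpha}(1+r/\ve)^{-3}$. This quantity is at most $1$ and tends to $0$ as $\ve\to0$. Hence
\begin{equation}\label{small}
\|D_\ve\|_{L^2(\operatorname{spt}\zeta)}=o(\ve^{\alpha/2}).
\end{equation}
We claim that for a.e.\ $(x,t)\in S$ and a.e.\ $y$,
\begin{equation}\label{incr}
\begin{gathered}
|w(y)-w(x)|+|u(y)-u(x)|+|M(w(y))-M(w(x))|\le C\big(\D^{1/2}+D_\ve(x)\big),\\
|w_\ve(x)-w(x)|+|M(w_\ve(x))-M(w(x))|\le CD_\ve(x).
\end{gathered}
\end{equation}
Suppose first that $|w(x)|\ge\theta/2$. By Lemma \ref{elem}, the left side of the first line is at most $C|w(y)-w(x)|\le C\D^{1/2}$. Averaging against $j_\ve\le CP_\ve$ gives $|u_\ve-u|\le CD_\ve$. The second line then follows from Lemma \ref{elem}.

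Suppose next that $|w(x)|<\theta/2$. Then $|w_\ve(x)|\ge\theta$, so $|u_\ve(x)-u(x)|\ge c$. Thus $|u(y)-u(x)|\ge c/2$ on a set of $y$ whose $j_\ve(x-\cdot)$-measure is bounded below. On that set $\D\ge|w(x)-w(y)|^{\mu+2}\ge c'$. So $D_\ve(x)$ is bounded below, and \eqref{incr} holds because $w$ is bounded.

\medskip\noindent\textbf{Step 3:} \emph{The commutator.}
Write $W=W_\ve$ and $E=M(w_\ve)W-\J*j_\ve$. By Lemma \ref{flux} with $\rho=\ve$,
\begin{align*}
E={}&\big(M(w_\ve)-M(w)\big)W+\int j_\ve(x-y)\big(M(w(x))-M(w(y))\big)W(y)\,dy\\
&+M(w)\,(\Gamma_\ve-\Gamma_\ve*j_\ve)*w-\big((\Gamma-\Gamma_\ve)*j_\ve\big)*\widetilde M(w)+R_\ve*j_\ve .
\end{align*}
The kernel $(\Gamma-\Gamma_1)*j$ is smooth and compactly supported. Since $j$ is radial, $\Gamma_1-\Gamma_1*j=O(|z|^{-N-\alpha-1})$ at infinity. By scaling, the two odd kernels in the second line are bounded by $C\ve^{1-\alpha}P_\ve$. Also $|W|\le C\ve^{1-\alpha}$. So \eqref{incr} and the Cauchy--Schwarz inequality give, on $S$,
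\begin{gather*}
|E|\le C\ve^{1-\alpha}D_\ve+|R_\ve|*j_\ve,\qquad |\nabla u_\ve|\le C\ve^{-1}D_\ve,\\
|\dv W|=|\LL_{\ve,\infty}w|\le C\big(\ve^{-\alpha/2}\mathsf e^{1/2}+\ve^{-\alpha}D_\ve\big).
\end{gather*}
With \eqref{small} and Lemma \ref{flux} we obtain
\begin{equation}\label{norms}
\|E\|_{L^2(S)}=o(\ve^{1-\frac\alpha2}),\quad
\|\nabla(\phi(w_\ve)\zeta)\|_{L^2}=O(\ve^{\frac\alpha2-1}),\quad
\|\dv W\|_{L^2(S)}=O(\ve^{-\frac\alpha2}).
\end{equation}

\medskip\noindent\textbf{Step 4:} \emph{Passing to the limit.}
We have $\partial_tu_\ve=-\dv(\J*j_\ve)\in L^2_{\rm loc}$, and $\phi\circ\beta^{-1}$ is smooth. Multiply this equation by $\phi(w_\ve)\zeta$ and use
\[
M(w_\ve)\nabla(\phi(w_\ve)\zeta)=\nabla(G(w_\ve)\zeta)+H(w_\ve)\nabla\zeta .
\]
This gives
\[
\iint\Big(F(w_\ve)\partial_t\zeta+H(w_\ve)W\cdot\nabla\zeta-G(w_\ve)\zeta\dv W\Big)=\iint_S E\cdot\nabla(\phi(w_\ve)\zeta).
\]
The right side tends to zero by \eqref{norms}. On $\operatorname{spt}\zeta$, the functions $F,G,H$ change by at most $CD_\ve1_S$ when $w_\ve$ is replaced by $w$. By \eqref{small}, \eqref{norms} and $|W|\le C\ve^{1-\alpha}$, this replacement costs $o(1)$. Therefore
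\[
\lim_{\ve\to0}\iint\Big(F(w)\partial_t\zeta+H(w)W_\ve\cdot\nabla\zeta-G(w)\zeta\dv W_\ve\Big)=0 .
\]
For $\ve<\rho$, write $W_\ve=W_\rho+K*w$ with $K=\Gamma_\ve-\Gamma_\rho$. By \eqref{divW}, $\dv(K*f)=\LL_{\ve,\rho}f$. Apply \eqref{odd} with $g=H$ and \eqref{even} with $g=G$. The contribution of $K*w$ is
\[
-\iint\Psi(w)\LL_{\ve,\rho}\zeta-\iiint\B_H\,K(x-y)\cdot\nabla\zeta(x,t)-\alpha\iiint_{\ve<r<\rho}\zeta(x,t)\frac{\B_G}{r^{N+\alpha}} .
\]
Now let $\ve\to0$, using \eqref{dom}, \eqref{CS} and dominated convergence.
\end{proof}

\subsection{Tail Estimates}

Until the end of Section \ref{sec5} we work in the following setting.
\begin{equation}\label{S}
\begin{gathered}
w\text{ is a weak solution in }\R^N\times(-4^\alpha,0),\\
w\in\I\text{ a.e.\ in }Q_4,\text{ where }\I\subset[-1,1]\text{ is a closed interval.}
\end{gathered}
\end{equation}
The tail is
\[
\T=\esssup_{-4^\alpha<t<0}\int_{|y|>4}\frac{\dist(w(y,t),\I)}{|y|^{N+\alpha-1}}\,dy .
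\]
For $0<\rho\le1$, the function $w(\rho x,\rho^\alpha t)$ satisfies \eqref{S} with the same $\I$. Its tail is at most $\rho^{\alpha-1}\T\le\T$.

\begin{lemma}\label{tail}
Suppose that $\max\I\le k+\ve$ and $\T\le\ve\le4$, and let $0<h\le1$. For a.e.\ $x\in B_3$ and a.e.\ $t$ we have $|W_h|\lesssim h^{1-\alpha}$. If moreover $w(x,t)>k$, then
\[
\dv W_h(x,t)\ge\alpha\int_{r>h}\frac{(k-w(y,t))_+}{r^{N+\alpha}}\,dy-C\ve h^{-\alpha}.
\]
\end{lemma}
\begin{proof}
The function $d(y)=\dist(w(y,t),\I)$ vanishes in $B_4$, and $r\ge|y|/4\ge1$ for $|y|\ge4$. Since $|w|\le1+d$, we get $|W_h|\le\|\Gamma_h\|_{L^1}+C\T$. If $w(x)>k$, then
\[
w(x)-w(y)\ge(k-w(y))_+-\ve-d(y).
\]
Insert this into \eqref{divW}.
\end{proof}

\subsection{Energy estimates}

Fix a level $k$ with $\frac12\le|k|\le1$. Take $\phi(a)=(a-k)_+$ in \eqref{FGH}, and let $F,G,H,\Psi$ vanish on $(-\infty,k]$. Then $G'=M1_{\{\sigma>k\}}$, and hence
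\begin{equation}\label{good}
\B_G(a,b)\ge G(a)\,(k-b)_+\ge0 .
\end{equation}
So $\B_G$ contains the good term. The next lemma shows that $\B_G$ also controls the drift.

\begin{lemma}\label{pointwise}
If $a,b\in[-1,1]$ and $a,b\le k+\ve$, then
\[
F(a)\approx(a-k)_+^2,\qquad 0\le G(a)\le\ve,\qquad |H(a)|+|\Psi(a)|\lesssim\ve^2,\qquad |\B_H(a,b)|\lesssim\ve\,\B_G(a,b)^{1/2}.
\]
\end{lemma}
\begin{proof}
The first three bounds follow from Lemma \ref{elem}, since $\frac12\le|a|+|k|\le2$. For the last one, put $a'=\max\{a,k\}$ and $b'=\max\{b,k\}$. We may assume $a'\ne b'$, as otherwise both sides vanish. Let
\[
n=|a'|+|b'|,\qquad Z=|a'-b'|^2+(k-b)_+|a'-b'| .
\]
On $[a',b']$ we have $|b-\sigma|=|b'-\sigma|+(k-b)_+$. So Lemma \ref{elem} gives
\[
I_p:=\int_{[a',b']}|\sigma|^p|b-\sigma|\,d\sigma\approx n^pZ\qquad\text{for }p=\mu-1,\ \mu .
\]
Now $\B_G=I_\mu$ and $|\B_H|\le\mu\ve I_{\mu-1}$, so $|\B_H|^2\lesssim\ve^2n^{\mu-2}Z\,\B_G$.

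If $b\ge k$, then $Z\le n^2$. If $b<k$, then $n\ge|k|\ge\frac12$ and $Z\le8$. In both cases $n^{\mu-2}Z\lesssim n^\mu\lesssim1$.
\end{proof}

\begin{theorem}\label{energy}
Assume \eqref{S}, $\max\I\le k+\ve$ and $\T\le\ve\le4$. Let $0<h\le1$ and $h<R\le3$. Let $\eta\in C_c^\infty(B_{R-h})$ satisfy $0\le\eta\le1$ and $h|\nabla\eta|+h^2|\nabla^2\eta|\lesssim1$. Then, in the sense of distributions in $t$,
\begin{multline*}
\frac d{dt}\int F(w)\eta^2\,dx+\frac14\iint_{r<h}\eta^2(x)\frac{\B_G}{r^{N+\alpha}}\,dy\,dx
+\frac14\iint\eta^2(x)\frac{G(w(x))\,(k-w(y))_+}{r^{N+\alpha}}\,dy\,dx\\
\lesssim\frac{\ve^2}{h^{\alpha}}\,|A(k,R,t)| .
\end{multline*}
\end{theorem}
\begin{proof}
Use \eqref{identity} with $\rho=h$ and with $\zeta$ equal to $\eta^2$ times a nonnegative function of $t$. Write $Y=\ve^2h^{-\alpha}|A(k,R,t)|$.

The function $\LL_{0,h}\eta^2$ is supported in $B_R$ and bounded by $Ch^{-\alpha}$. By Lemmas \ref{tail} and \ref{pointwise},
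\begin{gather*}
\Big|\int H(w)W_h\cdot\nabla\eta^2\Big|+\Big|\int\Psi(w)\LL_{0,h}\eta^2\Big|\lesssim Y,\\
\int G(w)\eta^2\dv W_h\ge\alpha\iint_{r>h}\eta^2(x)\frac{G(w(x))(k-w(y))_+}{r^{N+\alpha}}-CY .
\end{gather*}
For $x\in\operatorname{spt}\eta$ and $r<h$, both $x$ and $y$ lie in $B_R$. Moreover $\B_H=0$ unless one of them lies in $A(k,R,t)$. Lemma \ref{pointwise} and Young's inequality give
\[
|\B_H|\,r\,|\nabla\eta^2(x)|\le\frac12\eta^2(x)\B_G+C\ve^2\frac{r^2}{h^2}\big(1_{A(k,R,t)}(x)+1_{A(k,R,t)}(y)\big).
\]
Integrated against $r^{-N-\alpha}$ over $\{r<h\}$, the last term contributes at most $CY$.

Since $\alpha>1$, the term $\frac12\iint_{r<h}\eta^2\B_G\,r^{-N-\alpha}$ remains on the left. Applying \eqref{good} to half of it completes the proof.
\end{proof}

\subsection{Shrinking Lemma}

The following lemma is the counterpart for \eqref{eqw} of the shrinking lemma in \cite{APT}. It needs no isoperimetric inequality, and its rate is linear in the ratio of the levels.

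\begin{lemma}\label{shrink}
Assume \eqref{S} with $\max\I=1$. If $0<4\ve\le\delta\le\frac12$ and $\T\le\ve$, then
\[
\int_{-1}^0\big|B_2\setminus A(1-\delta,2,t)\big|\;\big|A(1-\ve,2,t)\big|\,dt\lesssim\frac\ve\delta .
\]
\end{lemma}
\begin{proof}
Apply Theorem \ref{energy} with $k=1-2\ve$, with $2\ve$ in place of $\ve$, and with $R=3$, $h=\frac12$ and $\eta=1$ on $B_2$. Since $0\le\int F(w)\eta^2\lesssim\ve^2$, the integral of the good term over $(-1,0)$ is at most $C\ve^2$.

Let $x\in A(1-\ve,2,t)$ and $y\in B_2\setminus A(1-\delta,2,t)$. Then $G(w(x))\ge2^{-\mu}\ve$, $k-w(y)\ge\delta/2$ and $r\le4$. The claim follows on dividing by $\ve\delta$.
\end{proof}

\subsection{De Giorgi iteration Lemma}

\begin{lemma}\label{DG}
There is $\nu_0\in(0,1)$, depending only on the data, with the following property. Assume \eqref{S}, and let $k$ and $\Delta>0$ satisfy
\[
[k,k+\Delta]\subset[-1,-\tfrac12]\cup[\tfrac12,1],\qquad \max\I\le k+8\Delta,\qquad \T\le8\Delta .
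\]
If $0<\rho\le1$ and $|\{w>k\}\cap Q_{2\rho}|\le\nu_0|Q_{2\rho}|$, then $w\le k+\Delta$ a.e.\ in $Q_\rho$.
\end{lemma}
\begin{proof}
By scaling we may take $\rho=1$. For $n\ge0$ set
\[
k_n=k+(1-2^{-n})\Delta,\qquad \rho_n=1+2^{-n},\qquad Y_n=|\{w>k_n\}\cap Q_{\rho_n}|,
\]
and let $f_n=\min\{(w-k_n)_+,\,k_{n+1}-k_n\}$.

Consider $F$ and $G$ at the level $k_n$. The interval $[w(x),w(y)]\cap[k_n,k_{n+1}]$ has length $|f_n(x)-f_n(y)|$, and $M\ge2^{-\mu}$ on it. Hence
\[
\B_G\ge2^{-\mu-1}|f_n(x)-f_n(y)|^2 .
\]
By Lemma \ref{pointwise}, we also have $f_n^2\lesssim F(w)\lesssim\Delta^21_{\{w>k_n\}}$ in $Q_4$.

Apply Theorem \ref{energy} with $\ve=8\Delta$, $R=\rho_n$, $h=2^{-n-2}$ and $\eta=1$ on $B_{\rho_{n+1}}$. Multiply by a time cutoff that rises from $0$ at $-\rho_n^\alpha$ to $1$ at $-\rho_{n+1}^\alpha$, and integrate. This controls the part of $[f_n]^2$ with $r<h$. The part with $r\ge h$ is at most $Ch^{-\alpha}\int f_n^2$. Thus
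\[
\esssup_{-\rho_{n+1}^\alpha<t<0}\|f_n\|^2_{L^2(B_{\rho_{n+1}})}+\int_{-\rho_{n+1}^\alpha}^0[f_n]^2_{B_{\rho_{n+1}}}\,dt\lesssim4^n\Delta^2Y_n .
\]
Since $f_n=2^{-n-1}\Delta$ on $\{w>k_{n+1}\}$, Theorem \ref{sob} yields
\[
Y_{n+1}\le C\,16^{\,n(1+\alpha/N)}\,Y_n^{1+\alpha/N}.
\]
By the lemma on fast geometric convergence \cite[Chapter I, Lemma 4.1]{DiB}, $Y_n\to0$ if $Y_0$ is below a constant depending only on the data.
\end{proof}

The set $\{w>k\}$ in this lemma may contain points where $w=0$. Only the levels in $[k,k+\Delta]$ have to be nondegenerate.

\section{Expansion of positivity in time}

In this section and the next, the function whose positivity expands is $1-w$.

\begin{lemma}\label{time}
There is $\theta\in(0,1)$, depending only on the data, with the following property. Assume \eqref{S} with $\max\I=1$, and let $\T\le\ve\le\frac12$. For a.e.\ $t_1\in(-\theta,0)$ with $|A(1-\ve,2,t_1)|\le\theta$, we have
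\[
|A(1-\ve/2,1,t)|\le\tfrac12|B_1|\qquad\text{for a.e.\ }t\in(t_1,0).
\]
\end{lemma}
\begin{proof}
Use Theorem \ref{energy} with $k=1-\ve$, $R=3$, $h=1$ and $\eta=1$ on $B_1$. Since $F(w)\approx(w-k)_+^2$, for a.e.\ $t_1<t$ we get
\[
\ve^2|A(1-\ve/2,1,t)|\lesssim\ve^2|A(1-\ve,2,t_1)|+\ve^2(t-t_1)\le2\theta\ve^2 .
\]
Choose $\theta$ small.
\end{proof}

\section{Expansion of positivity for equations with nonlocal pressure}\label{sec5}

Define $\rho_*$ by $(2\rho_*)^\alpha=\theta$, with $\theta$ from Lemma \ref{time}.

\begin{proposition}\label{expand}
For each $\nu\in(0,1)$ there are $\sigma\in(0,1)$ and $\rho_{**}\in(0,\rho_*)$, depending only on $\nu$ and the data, with the following property. Assume \eqref{S} with $\max\I=1$. Let $0<\delta\le\frac12$, and suppose that
\[
|\{w\le1-\delta\}\cap Q_{2\rho_*}|\ge\nu|Q_{2\rho_*}| .
\]
Then either $\T>\sigma\delta$, or $w\le1-\sigma\delta$ a.e.\ in $Q_{\rho_{**}}$.
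\end{proposition}
\begin{proof}
We will choose $\sigma_1\le\frac14$ and $\sigma_2\le\frac18$. Put
\[
\ve_1=\sigma_1\delta,\qquad \ve_2=\sigma_2\ve_1,\qquad \sigma=\sigma_1\sigma_2/2 .
\]
Suppose that $\T\le\sigma\delta=\ve_2/2$. This implies every tail condition used below.

\medskip\noindent\textbf{Step 1:} \emph{Obtaining a good time slice.}
The hypothesis gives
\[
\int_{-\theta}^{-\nu\theta/2}|B_2\setminus A(1-\delta,2,t)|\,dt\ge\frac\nu2|Q_{2\rho_*}| .
\]
Apply Lemma \ref{shrink} with $\ve=\ve_1$, and choose $\sigma_1$ with $C\sigma_1<\frac{\theta\nu}2|Q_{2\rho_*}|$. Then $|A(1-\ve_1,2,t_1)|\le\theta$ for a set of times $t_1\in(-\theta,-\nu\theta/2)$ of positive measure.

\medskip\noindent\textbf{Step 2:} \emph{Reaching the top of the cylinder.}
By Lemma \ref{time},
\[
|B_2\setminus A(1-\ve_1/2,2,t)|\ge\tfrac12|B_1|\qquad\text{for a.e.\ }t\in(-\nu\theta/2,0).
\]

\medskip\noindent\textbf{Step 3:} \emph{Shrinking again.}
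Define $\rho_{**}$ by $(2\rho_{**})^\alpha=\nu\theta/2$. Apply Lemma \ref{shrink} with $\ve_1/2$ in place of $\delta$ and with $\ve=\ve_2$. By Step 2,
\[
|\{w>1-\ve_2\}\cap Q_{2\rho_{**}}|\le C\sigma_2 .
\]
Choose $\sigma_2$ so that the right side is at most $\nu_0|Q_{2\rho_{**}}|$.

\medskip\noindent\textbf{Step 4:} \emph{The pointwise bound.}
Lemma \ref{DG} with $k=1-\ve_2$ and $\Delta=\ve_2/2$ gives $w\le1-\ve_2/2$ a.e.\ in $Q_{\rho_{**}}$.
\end{proof}

From now on, $\sigma$ and $\rho_{**}$ are the constants corresponding to $\nu=\nu_0$, and $\sigma_0=\sigma/8$.

\begin{proposition}\label{reduce}
Assume \eqref{S} with $\I=[1-\omega,1]$, $0<\omega\le2$, and let $\T\le\sigma_0\omega$. Then, a.e.\ in $Q_{\rho_{**}}$, the values of $w$ lie in a subinterval of $\I$ of length at most $(1-\sigma_0)\omega$.
\end{proposition}
\begin{proof}
Let $\delta=\omega/8\le\frac14$. Suppose first that $|\{w<1-\delta\}\cap Q_{2\rho_*}|\le\nu_0|Q_{2\rho_*}|$. Apply Lemma \ref{DG} to $-w$ and the interval $-\I$, with $k=-1+\delta$ and $\Delta=\delta$. This gives $w\ge1-\omega/4$ in $Q_{\rho_*}$.

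Otherwise Proposition \ref{expand} applies, and $w\le1-\sigma_0\omega$ in $Q_{\rho_{**}}$.
\end{proof}

\section{H\"older regularity for $s<\frac12$}\label{sec6}

Choose $\Lambda\ge4$, then $\lambda$, and then $\gamma_0>0$, so that
\begin{equation}\label{choice}
\frac{4|\partial B_1|}{\alpha-1}\Lambda^{1-\alpha}\le\sigma_0,\qquad
\lambda=\frac{2^{-|\chi|}\rho_{**}}{\Lambda},\qquad
\gamma_0\le\frac{\alpha-1}2,\qquad \lambda^{\gamma_0}\ge1-\sigma_0 .
\end{equation}

\begin{claim}\label{claim}
Let $w$ be a weak solution in $\R^N\times(-1,0)$ with $|w|\le1$. There are nested closed intervals $[-1,1]=\I_0\supset\I_1\supset\cdots$ of lengths $\omega_n=2\lambda^{\gamma_0n}$ with the following property. If $\ell_n=\max\{|a|:a\in\I_n\}$, then the cylinders
\[
\mathcal Q_n=B_{\lambda^n}\times(-\ell_n^{-\chi}\lambda^{\alpha n},0)
\]
are nested, and $w\in\I_n$ a.e.\ in $\mathcal Q_n$.
\end{claim}
\begin{proof}
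The case $n=0$ is clear. Suppose that $\I_0,\dots,\I_n$ have been constructed.

\medskip\noindent\textbf{Step 1:} \emph{Rescaling.}
Put
\[
v(x,t)=\pm\ell_n^{-1}w\big(\lambda^n\Lambda^{-1}x,\ \ell_n^{-\chi}(\lambda^n\Lambda^{-1})^\alpha t\big).
\]
Choose the sign so that $\I:=\pm\ell_n^{-1}\I_n=[1-\omega,1]$, where $\omega=\omega_n/\ell_n\le2$. By \eqref{scaling}, $v$ is a weak solution, and $v\in\I$ a.e.\ in $Q_\Lambda\supset Q_4$.

\medskip\noindent\textbf{Step 2:} \emph{The tail.}
Let $-4^\alpha<t<0$ and $\Lambda\lambda^{1-i}\le|y|<\Lambda\lambda^{-i}$ with $i\ge1$. The corresponding value of $w$ lies in $\I_{\max\{n-i,0\}}$, which contains $\I_n$. Hence
\[
\dist(v(y,t),\I)\le\lambda^{-\gamma_0i}\omega\le2\omega\,(|y|/\Lambda)^{(\alpha-1)/2}.
\]
Integrating over $|y|>\Lambda$ and using \eqref{choice}, we find $\T\le\sigma_0\omega$.

\medskip\noindent\textbf{Step 3:} \emph{The next interval.}
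By Proposition \ref{reduce}, there is $\I_{n+1}\subset\I_n$ of length $\lambda^{\gamma_0}\omega_n$ that contains the values of $w$ on the cylinder corresponding to $Q_{\rho_{**}}$. Since $\omega_n\le2\ell_n$ and $\sigma_0\le\frac14$,
\[
\ell_n\ge\ell_{n+1}\ge\ell_n-\sigma_0\omega_n\ge\ell_n/2 .
\]
In the variables of $v$, the cylinder $\mathcal Q_{n+1}$ has radius $\Lambda\lambda\le\rho_{**}$. Its height is at most $2^{|\chi|}(\Lambda\lambda)^\alpha\le\rho_{**}^\alpha$. So it lies in $Q_{\rho_{**}}$, which completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Fix $(x_1,t_1)$ with $t_0\le t_1<T$, and translate it to the origin. Apply \eqref{scaling} with $\ell=L^q$ and $\rho^\alpha=\ell^\chi t_0=L^{m+q-2}t_0$. The rescaled solution satisfies the hypotheses of Claim \ref{claim}.

Since $\lambda^n\le\omega_n/2\le\ell_n\le1$, we have
\[
\mathcal Q_n\supset B_{\lambda^n}\times(-\lambda^{(\alpha+|\chi|)n},0).
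\]
The essential oscillation on this set is at most $2\lambda^{\gamma_0n}$. As the vertex was arbitrary, $w$ has a representative that is H\"older continuous with exponent $\gamma_0/(\alpha+|\chi|)$ in the rescaled variables. Finally, $\beta$ is H\"older continuous on $[-1,1]$ with exponent $\min\{1,\kappa\}$. Scaling back gives the theorem with $\gamma=\min\{1,\kappa\}\,\gamma_0/(\alpha+|\chi|)$.
\end{proof}

\begin{remark}
Letting $t_0\to\infty$ in Theorem \ref{thmA} shows that, for $s<\frac12$, bounded weak solutions in $\R^N\times(-\infty,0)$ are constant.
\end{remark}

\section{Loss of regularity at the free boundary}

From now on $q=1$. Thus $w=u$ and $\mu=m-1$, and we write $V=V[u]$.

\begin{proof}[Proof of Theorem \ref{thmB}]
Suppose that $u$ has the regularity excluded in (a) or (b). Fix $t_0<t_1<t_2$.

\medskip\noindent\textbf{Step 1:} \emph{The velocity is bounded.}
On $\R^N\times[t_1,t_2]$ the function $u$ is uniformly continuous and compactly supported. In case (a) the kernel $\Gamma$ is locally integrable. In case (b) we have $\gamma>\alpha-1$, so $\int_{r<1}|u(x)-u(y)|r^{1-N-\alpha}\,dy$ is bounded. In both cases $|V|\le B$ on $\R^N\times[t_1,t_2]$ for some $B$, and $\J=u^{m-1}V$ there. In particular, the mass $\int u\,dx$ is constant in time. It is constant on all of $(0,\infty)$, and hence positive, because $\J$ is supported in the support of $u$.

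\medskip\noindent\textbf{Step 2:} \emph{The support cannot spread.}
Given $\ve>0$, choose $a>0$ with $a^{m-2}B\le\ve$. This is where $m>2$ is used. Then choose $\delta>0$ such that $|u(x,t)-u(x,t')|\le a$ whenever $t,t'\in[t_1,t_2]$ and $|t-t'|\le\delta$.

Suppose that $u(\cdot,t')$ vanishes outside $B_R$. For $|x|\ge R$ and $t'\le t\le\min\{t'+\delta,t_2\}$ we have $u\le a$, and therefore $|\J|\le\ve u$. Let $\psi$ be smooth and nondecreasing, zero on $(-\infty,0]$ and positive on $(0,\infty)$. For these times,
\[
\frac d{dt}\int u\,\psi\big(|x|-R-\ve(t-t')\big)\,dx=\int\psi'\,\Big(\J\cdot\frac x{|x|}-\ve u\Big)dx\le0 .
\]
So $u(\cdot,t)$ vanishes outside $B_{R+\ve(t-t')}$.

Iterate this from $t_1$ to $t_2$, then let $\ve\to0$ and $t_2\to\infty$. We find that $u(\cdot,t)$ vanishes outside one fixed ball $B_R$ for all $t\ge t_1$.

\medskip\noindent\textbf{Step 3:} \emph{Contradiction.}
By Step 2, H\"older's inequality and conservation of mass, for all $t\ge t_1$
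\[
\big[u^{(m+1)/2}\big]^2_{\R^N}\ge\int_{B_R}u^{m+1}(x,t)\int_{|y|>R}\frac{dy}{r^{N+\alpha}}\,dx\ge c>0,
\]
with $c$ independent of $t$. This contradicts \eqref{diss}.
\end{proof}

\section{Formation of shocks}

We first show that a continuous solution of a conservation law with a H\"older coefficient cannot have a narrow bump.

\begin{lemma}\label{cross}
Let $\mu\in(0,\infty)\setminus\{1\}$, $\vartheta,\delta\in(0,1)$ and $B\ge1$, and put $\mathcal R=[-\delta,\delta]\times[0,\delta]$. There is $\ve_0>0$, depending only on these numbers, with the following property. Suppose that $B^{-1}\le b\le B$ and $[b]_{C^\vartheta(\mathcal R)}\le B$, and that $0\le U\in C(\mathcal R)$ solves
\[
\partial_tU+\partial_x(bU^\mu)=0
\]
in distributions. Then there are no points $-\ve_0<x^-<x^0<x^+<\ve_0$ with $U(x^\pm,0)<1$ and $U(x^0,0)>2$.
\end{lemma}
\begin{proof}
Constants in this proof depend only on $\mu,\vartheta,\delta,B$. Suppose that such points exist. By the intermediate value theorem there are $x_1<x_2$ in $(-\ve_0,\ve_0)$ such that the values $a_i=U(x_i,0)$ satisfy $\{a_1,a_2\}=\{1,2\}$ and $a_1^{\mu-1}>a_2^{\mu-1}$.

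\medskip\noindent\textbf{Step 1:} \emph{Characteristics minimize an action.}
There is $v\in C^1(\mathcal R)$ with $\partial_xv=U$ and $\partial_tv=-bU^\mu$. Let $\varsigma$ be the sign of $\mu-1$, and put
\[
\mathsf L(p)=|\mu-1|\,(p/\mu)^{\mu/(\mu-1)},\qquad p>0 .
\]
Then $\mathsf L''>0$. Moreover $\varsigma(ap-a^\mu)\le\mathsf L(p)$ for $a\ge0$, with equality when $p=\mu a^{\mu-1}$. Hence, along any $C^1$ curve $Y$ with $\dot Y>0$,
\begin{equation}\label{action}
\varsigma\,\frac d{dt}v(Y(t),t)\le b\,\mathsf L(\dot Y/b),
\end{equation}
with equality if $\dot Y=\mu bU^{\mu-1}$.

\medskip\noindent\textbf{Step 2:} \emph{Characteristics are almost straight.}
By Peano's theorem there is a solution $X$ of $\dot X=\mu bU^{\mu-1}$ with $X(0)=x_i$. It can be continued as long as it stays in $\mathcal R$ and $\frac12<U(X,t)<3$. During this time $c\le\dot X\le C$.

Take a subinterval $I$ of length $h$. Let $\bar p$ be the mean of $\dot X$ on $I$, and let $Y$ be the chord of $X$ over $I$. The two curves have the same endpoints, so \eqref{action} gives
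\[
\int_I b(X,t)\,\mathsf L\big(\dot X/b(X,t)\big)\,dt\le\int_I b(Y,t)\,\mathsf L\big(\bar p/b(Y,t)\big)\,dt .
\]
Replacing $b$ by its value at one endpoint changes each side by at most $Ch^{1+\vartheta}$. Uniform convexity of $\mathsf L$ on compact intervals then yields
\[
\frac1h\int_I|\dot X-\bar p|^2\,dt\le Ch^\vartheta .
\]
Sum this bound over dyadic intervals shrinking to $0$ and to $t$. Since $\dot X$ is continuous, we get $|\dot X(t)-\dot X(0)|\le Ct^{\vartheta/2}$. As $b$ is H\"older continuous, it follows that $|U(X(t),t)-a_i|\le Ct^{\vartheta/2}$.

\medskip\noindent\textbf{Step 3:} \emph{Two characteristics meet.}
By Step 2 there are $h_0>0$ and $c_0>0$ such that, for $\ve_0$ small, the curves $X_1$ and $X_2$ exist on $[0,h_0]$ and satisfy
\[
|U(X_i(t),t)-a_i|<\tfrac14,\qquad \dot X_1-\dot X_2\ge c_0 .
\]
If $2\ve_0<c_0h_0$, the curves meet. At the meeting point $U$ takes two different values, which is absurd.
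\end{proof}

In the next proof we use the bound
\begin{equation}\label{timereg}
\|V(t)*j_h-V(t')*j_h\|_\infty\le Ch^{-\alpha}\int_{t'}^t\|\J\|_\infty\,d\tau,\qquad 0\le t'<t,\quad h>0 .
\end{equation}
It follows by testing the equation with translates of $\Gamma*j_h$, because $\|\nabla(\Gamma*j_h)\|_{L^1}\le Ch^{-\alpha}$. This test function is admissible: $u$ is integrable, and a cutoff at radius $R$ produces an error $O(R^{-\alpha})$ in the flux term.

\begin{proof}[Proof of Theorem \ref{thmC}]
Fix $\psi\in C_c^\infty(-1,1)$ with $0\le\psi\le3$ and $\psi(0)=3$.

\medskip\noindent\emph{Part (a).}
Here $\alpha<1$. Fix a nonzero radial $\bar u\in C_c^\infty(B_{1/2})$ with $0\le\bar u\le1$. For $\ve<\frac14$ let
\[
u_0(x)=\bar u(x)+\psi\big((|x|-1)/\ve\big).
\]
Let $u$ be a solution as in the statement, and suppose that it is continuous in $\R^N\times(0,1)$.

By \eqref{bounds}, $V$ and $\J$ are bounded independently of $\ve$. Since $\|\Gamma(\cdot+z)-\Gamma\|_{L^1}\le C|z|^{1-\alpha}$, we have $[V(t)]_{C^{1-\alpha}}\le C$. Together with \eqref{timereg} for $h=t-t'$, this bounds $V$ in $C^{1-\alpha}(\R^N\times[0,1))$, uniformly in $\ve$.

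We have $V[\bar u](e_1)\cdot e_1>0$, and $\|V[u_0-\bar u]\|_\infty\to0$ as $\ve\to0$. So there are $c>0$ and $\delta\in(0,\frac14)$ such that, for all small $\ve$,
\[
V(\xi e_1,t)\cdot e_1\ge c\qquad\text{for }|\xi-1|\le\delta,\ 0\le t\le2\delta .
\]
In this region, the function $U(\xi,t)=\xi^{N-1}u(\xi e_1,t)$ solves
\[
\partial_tU+\partial_\xi(bU^\mu)=0,\qquad b=\xi^{(N-1)(1-\mu)}\,V(\xi e_1,t)\cdot e_1 .
\]
No symmetry is needed for this when $N=1$. The coefficient $b$ satisfies the hypotheses of Lemma \ref{cross} uniformly in $\ve$. Fix a small $\ve<\ve_0/2$.

As $t\downarrow0$, $u(t)$ converges weakly to $u_0$. So for small $t_1\in(0,\delta)$ there are points $\xi^-<\xi^0<\xi^+$ within $2\ve$ of $1$ such that $U(\xi^\pm,t_1)<1$ and $U(\xi^0,t_1)>2$. This contradicts Lemma \ref{cross}, translated to the point $(1,t_1)$.

\medskip\noindent\emph{Part (b).}
Here $\Gamma(z)=1/z$. Suppose that the estimate holds. Let $\ve_0<1$ be given by Lemma \ref{cross} with $\vartheta=\gamma/2$, $\delta=\frac12$ and $B=2$. For large $n$, consider a solution with datum
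\[
u_0(x)=\psi(2x/\ve_0)+1_{(-e^n,-2)}(x).
\]
The constants below are independent of $n$.

The Hilbert transform preserves $C^\gamma$ seminorms, so $[V(t)]_{C^\gamma}\le Ct^{-\gamma}$. By \eqref{bounds} and $|\Gamma*j_1|\le C/(1+|z|)$, we have $|V*j_1|\le Cn$. Hence $\|\J(t)\|_\infty\le C(n+t^{-\gamma})$, and
\begin{equation}\label{fluxint}
\int_0^{\tau/n}\|\J\|_\infty\,dt\le C\tau^{1-\gamma}\qquad\text{for }0<\tau\le1 .
\end{equation}
In the time variable $\tau=nt$, the equation reads $\partial_\tau u+\partial_x(bu^\mu)=0$ with $b=V/n$.

By \eqref{fluxint}, $u$ stays weakly close to $u_0$ for small $\tau$, uniformly in $n$. So we can fix $\tau_0\in(0,\frac12)$, independent of $n$, such that at time $\tau_0$ there are three intervals in $(-\ve_0,\ve_0)$, from left to right, on which the averages of $u$ are $<1$, $>2$ and $<1$.

For $\tau\in[\tau_0,1]$, the $C^\gamma$ seminorms of $u$ and $V$ in $x$ are at most $Cn^\gamma$, and $\|\J\|_\infty\le Cn$. Use \eqref{timereg}, and its analogue for $u*j_h$, with $h=|\tau-\tau'|^{1/2}$. It follows that $u$ is continuous for these times, and that $[V]_{C^{\gamma/2}}\le Cn^\gamma$ on $[-1,1]\times[\tau_0,1]$.

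At time zero, $V*j_1=n+O(1)$ on $[-1,1]$. By \eqref{timereg} and \eqref{fluxint} this remains true up to $\tau=1$. Since $|V-V*j_1|\le Cn^\gamma$ for $\tau\ge\tau_0$, we conclude that
\[
\|b-1\|_{C^{\gamma/2}([-1,1]\times[\tau_0,1])}\le Cn^{\gamma-1}.
\]
For large $n$, this contradicts Lemma \ref{cross}, translated to the time $\tau_0$.
\end{proof}

\begin{remark}
For nonnegative solutions with $q=1$, the picture is now as follows. The middle row is due to \cite{CSV,CV2}.
\begin{center}
\begin{tabular}{|c|c|c|c|}
\hline
 & $s<\frac12$ & $s=\frac12$ & $s>\frac12$\\ \hline
$1<m<2$ & H\"older & the estimate fails ($N=1$) & shocks can form\\ \hline
$m=2$ & H\"older & H\"older & H\"older\\ \hline
$m>2$ & H\"older & H\"older continuity fails & continuity fails\\ \hline
\end{tabular}
\end{center}
Two questions remain open at the endpoint $s=\frac12$. We do not decide whether solutions with $m\ne2$ are continuous. Nor do we decide whether, for $1<m<2$, each solution is locally H\"older continuous with constants that depend on more than its supremum.
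\end{remark}

\begin{remark}\label{rem:why}
The threshold has a simple explanation. For $s<\frac12$ the kernel $\Gamma$ is integrable at infinity, so distant mass contributes only a small tail to the velocity. For $s\ge\frac12$, distant mass creates an almost constant velocity $V_0$ that can dominate the diffusion at small scales. The resulting term $V_0\cdot\nabla u^{m-1}$ can be removed by a moving frame when $m=2$. For every other $m$ it is genuinely nonlinear and makes characteristics cross.
\end{remark}

\begin{thebibliography}{99}
\bibitem{APT} K. Adimurthi, H. Prasad, V. Tewary, Local H\"older regularity for nonlocal parabolic $p$-Laplace equations, arXiv preprint (2022).
\bibitem{ADV} N. Alibaud, J. Droniou, J. Vovelle, Occurrence and non-appearance of shocks in fractal Burgers equations, J. Hyperbolic Differ. Equ. 4 (2007).
\bibitem{BIK} P. Biler, C. Imbert, G. Karch, The nonlocal porous medium equation: Barenblatt profiles and other weak solutions, Arch. Ration. Mech. Anal. 215 (2015).
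\bibitem{BKM} P. Biler, G. Karch, R. Monneau, Nonlinear diffusion of dislocation density and self-similar solutions, Comm. Math. Phys. 294 (2010).
\bibitem{CCV} L. Caffarelli, C. H. Chan, A. Vasseur, Regularity theory for parabolic nonlinear integral operators, J. Amer. Math. Soc. 24 (2011).
\bibitem{CSV} L. Caffarelli, F. Soria, J. L. V\'azquez, Regularity of solutions of the fractional porous medium flow, J. Eur. Math. Soc. 15 (2013).
\bibitem{CV1} L. Caffarelli, J. L. V\'azquez, Nonlinear porous medium flow with fractional potential pressure, Arch. Ration. Mech. Anal. 202 (2011).
\bibitem{CV2} L. Caffarelli, J. L. V\'azquez, Regularity of solutions of the fractional porous medium flow with exponent $1/2$, St. Petersburg Math. J. 27 (2016).
\bibitem{CGV} J. A. Carrillo, D. G\'omez-Castro, J. L. V\'azquez, Vortex formation for a non-local interaction model with Newtonian repulsion and superlinear mobility, Adv. Nonlinear Anal. 11 (2022).
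\bibitem{CDS} F. M. Cassanello, F. De Filippis, C. Stanko, Integral Harnack inequality and expansion of positivity for fractional porous medium equation, arXiv:2609.18809.
\bibitem{CCFS} A. Cheskidov, P. Constantin, S. Friedlander, R. Shvydkoy, Energy conservation and Onsager's conjecture for the Euler equations, Nonlinearity 21 (2008).
\bibitem{CC} A. C\'ordoba, D. C\'ordoba, A maximum principle applied to quasi-geostrophic equations, Comm. Math. Phys. 249 (2004).
\bibitem{Cozzi} M. Cozzi, Regularity results and Harnack inequalities for minimizers and solutions of nonlocal problems: a unified approach via fractional De Giorgi classes, J. Funct. Anal. 272 (2017).
\bibitem{Daf} C. M. Dafermos, Continuous solutions for balance laws, Ric. Mat. 55 (2006).
\bibitem{DD} N. A. Dao, J. I. D\'iaz, Energy and large time estimates for nonlinear porous medium flow with nonlocal pressure in $\R^N$, Arch. Ration. Mech. Anal. 238 (2020).
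\bibitem{DiB} E. DiBenedetto, Degenerate Parabolic Equations, Springer, 1993.
\bibitem{DZZ} M. Ding, C. Zhang, S. Zhou, Local boundedness and H\"older continuity for the parabolic fractional $p$-Laplace equations, Calc. Var. Partial Differential Equations 60 (2021).
\bibitem{ITV} C. Imbert, R. Tarhini, F. Vigneron, Regularity of solutions of a fractional porous medium equation, Interfaces Free Bound. 22 (2020).
\bibitem{Li} Z. Li, Continuity of solutions to nonlocal nonlinear diffusion equations, arXiv:2611.11235.
\bibitem{Liao1} N. Liao, A unified approach to the H\"older regularity of solutions to degenerate and singular parabolic equations, J. Differential Equations 268 (2020).
\bibitem{Liao2} N. Liao, H\"older regularity for parabolic fractional $p$-Laplacian, Calc. Var. Partial Differential Equations 63 (2024).
\bibitem{PQR} A. de Pablo, F. Quir\'os, A. Rodr\'iguez, Nonlocal filtration equations with rough kernels, Nonlinear Anal. 137 (2016).
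\bibitem{STV1} D. Stan, F. del Teso, J. L. V\'azquez, Finite and infinite speed of propagation for porous medium equations with nonlocal pressure, J. Differential Equations 260 (2016).
\bibitem{STV2} D. Stan, F. del Teso, J. L. V\'azquez, Existence of weak solutions for a general porous medium equation with nonlocal pressure, Arch. Ration. Mech. Anal. 233 (2019).
\end{thebibliography}

\end{document}
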